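# Supersingular cycles and the Tate conjecture for orthogonal Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an orthogonal Shimura variety over $\mathbb Q$, of dimension $n$ and arbitrary level. We prove the Tate conjecture for cycles of every dimension $r<n/2$ on the reductions of $X$, and of its smooth toroidal compactifications, modulo a set of primes of positive density. For the varieties $X$ attached to even unimodular lattices the density is one. The Tate classes of $X$ modulo these primes are spanned by finitely many cycles in the supersingular locus, and their rank is the Hodge number $h^{r,r}$. Special cycles are known to suffice for $r<(n+1)/3$. We show that beyond this range the classes need not lift to characteristic zero. The proof rests on a factorization of the Hecke polynomial along each stratum of finite height.

## 1. Introduction

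An orthogonal Shimura variety $X$ of dimension $n$ carries special cycles of every codimension. The cones they generate were studied by Bruinier and Möller [BM19] in codimension 1, and by Zuffetti [Zuf22] in codimension 2. How much these cones say about arbitrary cycles depends on whether special cycles span all algebraic classes. By Bergeron, Li, Millson and Mœglin [BMM17], [BLMM17], they span the classes of type $(r,r)$ when $r<(n+1)/3$. That bound is expected to be sharp, and no general source of further cycles is known in the middle third of the cohomology.

In this paper we show that, after reduction modulo $p$, the supersingular locus supplies all the missing cycles of dimension less than $n/2$.

We fix a rational quadratic space $V$ of signature $(n,2)$, with $n\ge3$. We put $G=\mathrm{SO}(V)$ and let $X$ be the Shimura variety over $\mathbb Q$ of level $K\subset G(\mathbb A_f)$. Cohomology is geometric, with coefficients in $\overline{\mathbb Q}_\ell\simeq\mathbb C$ for a fixed prime $\ell$. We write $H^i_{\rm pure}(X)=W_iH^i(X)$ for the part of lowest weight, and $h^{r,r}(X)$ for the corresponding Hodge number of $H^{2r}_{\rm pure}(X)$.

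A prime $p\nmid 2\ell$ is *good* if $K=K_pK^p$, where $K_p$ is the stabilizer of a self-dual lattice. We then denote by $X_p$ the reduction of $X$ over $\overline{\mathbb F}_p$, and by $F$ its Frobenius morphism.

**Definition 1.1.** Let $H$ be a cohomology group of degree $2j$ of a variety defined over $\mathbb F_p$. Its *Tate part* $\operatorname{Ta}H$ is the sum of the generalized eigenspaces of $F$ for the eigenvalues $\zeta p^j$, with $\zeta$ a root of unity.

The Tate conjecture for cycles of dimension $r$, together with the expected semisimplicity of $F$ on these eigenspaces, reads as follows.

**Conjecture 1.2** (Tate). The space $\operatorname{Ta}H_c^{2n-2r}(X_p)$ is spanned by classes of complete subvarieties of dimension $r$.

The supersingular locus of $X_p$ is stratified by Deligne–Lusztig varieties. We call the closures of the strata *supersingular cycles*. They are projective and finite in number. On moduli spaces of K3 surfaces, those of dimension $r$ are the components of the locus where the Artin invariant is at most $r+1$.

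**Theorem 1.3.** There is a set of primes $p$ of positive density such that the following hold for every $r<n/2$.

(i) The supersingular cycles of dimension $r$ span $\operatorname{Ta}H_c^{2n-2r}(X_p)$.

(ii) This space has dimension $h^{r,r}(X)$.

If $K$ is the stabilizer of an even unimodular lattice, the set may be chosen of density one.

The same method applies to projective models.

**Theorem 1.4.** Let $K$ be neat, and let $\overline X$ be a smooth projective toroidal compactification of $X$ with simple normal crossings boundary. There is a set of primes $p$ of positive density such that the following hold for every $r<n/2$.

(i) The Tate conjecture holds for cycles of dimension $r$ on $\overline X_p$. Their classes span $\operatorname{Ta}H^{2n-2r}(\overline X_p)$, which has dimension $h^{r,r}(\overline X)$.

(ii) Homological and numerical equivalence agree in codimension $r$ on $\overline X_p$.

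The Tate conjecture for these reductions is, to our knowledge, new in the range $(n+1)/3\le r<n/2$. This range is non-empty for $n=5$ and for all $n\ge7$. It cannot be reached by specializing cycles from characteristic zero, even if one assumes the Hodge and Tate conjectures there.

**Proposition 1.5.** Let $n\equiv11 \bmod 24$ and $r=(n+1)/3$. There is a space $V$ such that, for all small enough $K$, the Tate classes in $H_c^{2n-2r}(X_{\overline{\mathbb Q}})$ span a space of dimension smaller than $h^{r,r}(X)$.

The key result holds at every good prime. To a character $\theta$ of the spherical Hecke algebra $\mathcal H$ at $p$ we attach, in Section 3, its Hecke polynomial $P_\theta(t)$.

**Theorem 1.6.** Let $p$ be good and $2r\le n$. Let $\mathcal K\subseteq H^{2r}_{\rm pure}(X_p)$ be the space of classes of degree zero on every supersingular cycle of dimension $r$.

(i) The space $\mathcal K$ is stable under $\mathcal H$ and $F$.

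(ii) If $(\theta,\mu)$ is a joint eigenvalue of $(\mathcal H,F)$ on $\mathcal K$, then $(t-\mu)(t-p^{2r}/\mu)$ divides $P_\theta(t)$.

Thus a class with eigenvalue $p^r$ can escape the supersingular cycles only if $p^r$ is a double root of its Hecke polynomial. We exclude this for many primes by means of Galois representations.

The closest earlier results are those of Tian and Xiao [TX19] and of Xiao and Zhu [XZ17]. They show that the irreducible components of the basic locus account for generic Tate classes in the *middle* degree, by computing their intersection matrix. The case $2r=n$ of Theorem 1.6 is a statement of this kind. For $2r<n$ there is no such matrix, and the automorphic representations involved are non-tempered.

We argue instead on the complement of the supersingular locus. There we extend the factorization of the Hecke polynomial on the ordinary locus, see [Wed00], to all strata of finite height. The idea of playing the affineness of Newton strata against Hecke parameters is taken from Boyer [Boy19], who uses it to prove vanishing theorems. The use of Frobenius elements in Section 5 follows Serre [Ser81]; compare [Cha14] for K3 surfaces.

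Sections 2 and 3 contain the background. We prove Theorem 1.6 in Section 4, Theorem 1.3 in Section 5, and Theorem 1.4 in Section 6. Section 7 describes what remains open, and Section 8 proves Proposition 1.5. From Section 5 on we use Arthur's classification, as [BLMM17] does, and so inherit its reliance on the twisted weighted fundamental lemma. Theorem 1.6 is independent of it.

## 2. Background on the special fibre

In this section we recall the stratification of $X_p$ and deduce two facts about its cohomology. We fix a good prime $p$, and put $k=\overline{\mathbb F}_p$ and $W=W(k)$. Until the end of Section 4 we assume that $K^p$ is sufficiently small.

### 2.1. Integral models

The variety $X$ has a smooth canonical model $\mathcal X$ over $\mathbb Z_p$; see [Kis10], [MP16]. It is the quotient of the analogous model for $\mathrm{GSpin}(V)$ by a finite group acting freely. This cover carries the Kuga–Satake abelian scheme $\mathcal A$, of relative dimension $g$, and the associated morphism to a Siegel moduli scheme is finite.

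The cover has toroidal compactifications whose boundary is a relative normal crossings divisor [MP19]. Taking invariants, we obtain isomorphisms
$$H^i(X_p)\xleftarrow{\ \sim\ }H^i(\mathcal X_W)\xrightarrow{\ \sim\ }H^i(X_{\overline{\mathbb Q}}).\tag{2.1}$$
They respect weights, and identify $F$ with a geometric Frobenius element at $p$.

### 2.2. The strata of finite height

Every $x\in X_p(k)$ has a crystalline realization $D_x$. This is a self-dual quadratic $W$-lattice of rank $n+2$, with a semilinear isometry $\varphi$ of $D_x[1/p]$. The lattices $D_x$ and $\varphi D_x$ are *neighbours*, meaning that their intersection has colength one in both.

Let $w\ge2$ be the Witt index of $V_p=V\otimes\mathbb Q_p$. If all slopes of $\varphi$ vanish, then $x$ is *supersingular*. Otherwise the non-zero slopes are $-1/h$ and $1/h$, each with multiplicity $h$, for some $1\le h\le w$. We call $h$ the *height* of $x$.

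Let $S_h$ be the locus of height $h$, and let $X^{\rm ss}$ be the supersingular locus. The sets $Y_h=S_h\cup\dots\cup S_w\cup X^{\rm ss}$ form a closed filtration
$$X_p=Y_1\supset Y_2\supset\dots\supset Y_{w+1}=X^{\rm ss}.$$

The variety $S_h$ is smooth of pure dimension $n+1-h$. It is a single Ekedahl–Oort stratum, except for $h=n/2+1$, when it is a disjoint union of two; see [SZ22]. The $p$-rank of $\mathcal A$ on $S_h$ is $2^{1-h}g$. By [GK19], each Ekedahl–Oort stratum is the non-vanishing locus, inside its closure, of a section of a positive power of the Hodge bundle $\omega$. We call such a section a *Hasse invariant*.

**Lemma 2.1.** We have $H^i(Y_h,Y_{h+1})=0$ for $i<n+1-h$.

*Proof.* We may pass to the $\mathrm{GSpin}$ cover. Let $X_p^*$ be the minimal compactification, on which $\omega$ is ample, and let $X_p^{\rm tor}\to X_p^*$ be a smooth toroidal compactification. The boundary of $X_p^*$ consists of points and modular curves.

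We use the description of the completions along the boundary given in [MP19], [HMP20]. Above a zero-dimensional cusp, $\mathcal A$ degenerates to a torus. Above a modular curve $C$, the boundary is smooth over $C$, and the completion along it is formally smooth over $C$. On this completion $\mathcal A$ has the same formal group as an extension of an abelian scheme by a torus of dimension $g/2$. The abelian scheme comes from $C$ and is isogenous to a power of the universal elliptic curve.

Hence the $p$-rank is at least $g/2$ near the boundary, so $Y_3$ is projective. Moreover, near the boundary the non-ordinary locus of $X_p^{\rm tor}$ is the preimage of the supersingular points of the curves $C$. It is therefore smooth there, and transversal to the boundary.

If $h\ge3$, then $S_h$ is smooth and affine, and $H^i(Y_h,Y_{h+1})=H^i_c(S_h)$. The claim is Artin's vanishing theorem.

Let $h\le2$. Let $j\colon Y_h\to Y^*$ be the inclusion into the closure of $Y_h$ in $X_p^*$, normalized near the boundary. The complement of $Y_h$ has codimension at least two, so the Hasse invariant of $S_h$ extends to $Y^*$. Its zero locus $Z$ has pure codimension one, hence is the closure of $Y_{h+1}$. The open set $U=Y^*\setminus Z$ is affine.

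The complex $\mathcal F=Rj_*\overline{\mathbb Q}_\ell$ lies in perverse degrees $\ge n+1-h$ on $U$. By Artin's theorem, $H_c^i(U,\mathcal F)=0$ for $i<n+1-h$. It remains to check that $H^*(Z,\mathcal F)\to H^*(Y_{h+1})$ is an isomorphism, since then $H_c^i(U,\mathcal F)=H^i(Y_h,Y_{h+1})$. For $h=2$ we have $Z=Y_3$. For $h=1$ this follows from the transversality above and proper base change for $X_p^{\rm tor}\to Y^*$. ∎

### 2.3. The supersingular cycles

By Howard and Pappas [HP17], the projective variety $X^{\rm ss}$ has a finite stratification, the Bruhat–Tits stratification. A stratum $S$ of dimension $d$ is a Deligne–Lusztig variety of Coxeter type for the non-split group $\mathrm{SO}_{2d+2}$ over $\mathbb F_p$. By Lusztig [Lus76, §7], the group $H_c^{d+j}(S)$ vanishes unless $0\le j\le d$, and is then pure of weight $2j$.

The next lemma is a variant of the Tate conjecture for the closures of these strata, which is proved in [LZ22].

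**Lemma 2.2.** A class of weight $2r$ in $H^{2r}(X^{\rm ss})$ vanishes if it has degree zero on every supersingular cycle of dimension $r$.

*Proof.* Let $Z_r$ be the union of the strata of dimension at most $r$. The class restricts to zero on $Z_r$, so it comes from $H_c^{2r}(X^{\rm ss}\setminus Z_r)$. A stratum of dimension $d>r$ contributes to this group only in weight $2(2r-d)<2r$. ∎

## 3. The Hecke polynomial

In this section we define the Hecke polynomial and compute its constant term along an isotropic subspace.

Let $\mathcal L$ be the set of self-dual lattices in $V_p$, and let $\mathcal H$ be the algebra of endomorphisms of $\mathbb C[\mathcal L]$ commuting with $\mathrm O(V_p)$. Since $\mathcal L=G(\mathbb Q_p)/K_p$, this algebra acts on $H^*(X)$ by Hecke correspondences. The Satake isomorphism [Sat63] identifies $\mathcal H$ with the Laurent polynomials in $x_1,\dots,x_w$ that are invariant under permutations and inversions.

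**Definition 3.1.** The *Hecke polynomial* is
$$P(t)=\prod_{i=1}^w(t-p^{n/2}x_i)(t-p^{n/2}x_i^{-1})\in\mathcal H[t].$$
We denote by $P_\theta$ its image under a character $\theta$ of $\mathcal H$.

Let $N\subset V_p$ be isotropic of dimension $h$. Put $V_0=N^\perp/N$, and define $\mathcal L_0$ and $\mathcal H_0$ for $V_0$ as above. Fix a base point $\Lambda_1\in\mathcal L$. For $\Lambda\in\mathcal L$, define an integer $a(\Lambda)$ and a lattice $\Lambda_0\in\mathcal L_0$ by
$$\det(\Lambda\cap N)=p^{-a(\Lambda)}\det(\Lambda_1\cap N),\qquad \Lambda_0=(\Lambda\cap N^\perp)/(\Lambda\cap N).$$
We obtain a surjection
$$\kappa\colon\mathcal L\longrightarrow\mathbb Z\times\mathcal L_0,\qquad\Lambda\longmapsto(a(\Lambda),\Lambda_0).$$
Let $A$ be the shift $(a,\Lambda_0)\mapsto(a+1,\Lambda_0)$.

**Lemma 3.2.** There is a homomorphism $T\mapsto\overline T$ from $\mathcal H$ to $\mathcal H_0[A^{\pm1}]$, depending only on $h$, such that $\kappa T=\overline T\kappa$. The image of $P(t)$ is divisible by
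$$\Delta_h(t,A)=\prod_{j=0}^{h-1}(t-p^jA)(t-p^{n-j}A^{-1}).$$

*Proof.* The stabilizer of $N$ has Levi factor $\mathrm{GL}(N)\times\mathrm O(V_0)$ and modulus character $|\det|^{n+1-h}$. The homomorphism is the unnormalized constant term along this subgroup, followed by the push-forward along the valuation of the determinant on $\mathrm{GL}(N)$.

We compose it with a character of $\mathcal H_0[A^{\pm1}]$ sending $A$ to $\alpha$. On $\mathrm{GL}(N)$ this gives a one-dimensional representation, with parameters $\alpha p^{j-(h-1)/2}$ for $0\le j<h$. The modulus multiplies each of them by $p^{-(n+1-h)/2}$. By transitivity of the Satake transform, $h$ of the $x_i$ therefore take the values $\alpha p^{j-n/2}$. The divisibility follows, since $\mathcal H_0[A^{\pm1}]$ is reduced. ∎

**Remark 3.3.** The normalization can be checked on the neighbours of $\Lambda$, which correspond to the isotropic lines in $\Lambda/p\Lambda$. The $\sum_{j<h}p^j$ lines contained in the reduction of $\Lambda\cap N$ increase $a$ by one. The $\sum_{j<h}p^{n-j}$ lines not orthogonal to it decrease $a$ by one. The other lines leave $a$ unchanged.

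## 4. The Hecke polynomial factors on the strata of finite height

The aim of this section is the following result, from which we then deduce Theorem 1.6.

**Theorem 4.1.** The algebra $\mathcal H$ acts on the groups $H^i(Y_h,Y_{h'})$, for $1\le h<h'\le w+1$, with the following properties.

(i) The action commutes with $F$, with the exact sequences of triples, and with the map $H^i(X_p,X^{\rm ss})\to H^i(X)$.

(ii) If $(\theta,\mu)$ is a joint eigenvalue of $(\mathcal H,F)$ on $H^i(Y_h,Y_{h+1})$, then $\Delta_h(t,\mu)$ divides $P_\theta(t)$.

We first prove the corresponding statement on points, and then pass to cohomology.

### 4.1. The reduction of a Hecke orbit

Fix $x\in S_h(k)$. Write $D_x[1/p]=\mathbf D_-\oplus\mathbf D_0\oplus\mathbf D_+$ according to the sign of the slopes, and put $V_0=\mathbf D_0^{\varphi=1}$. Let $\mathcal D(x)$ be the set of self-dual lattices $D\subset D_x[1/p]$ such that $D$ and $\varphi D$ are neighbours.

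**Lemma 4.2.** The elements of $\mathcal D(x)$ are the lattices
$$\varphi^a(D_x\cap\mathbf D_-)\oplus(\Lambda_0\otimes W)\oplus\varphi^a(D_x\cap\mathbf D_+),\qquad(a,\Lambda_0)\in\mathbb Z\times\mathcal L_0.$$
Under the resulting bijection $\mathcal D(x)=\mathbb Z\times\mathcal L_0$, the map $\varphi$ is the shift $A$.

*Proof.* The Hodge slopes of $D\in\mathcal D(x)$ are $-1,0,\dots,0,1$, so the break points of the Newton polygon lie on the Hodge polygon. By [Kat79, Theorem 1.6.1], we have $D=D_-\oplus D_0\oplus D_+$, with $\varphi D_-\supset D_-$ and $\varphi D_0=D_0$. The $\varphi^{-1}$-stable lattices in a simple isocrystal of slope $-1/h$ form one orbit under $\varphi^{\mathbb Z}$. The lattice $D_0$ descends to $V_0$, and $D_+$ is dual to $D_-$. The converse is clear. ∎

We recall two results of Kisin. Let $E$ be a finite extension of $W[1/p]$.

First, there is a tensor functor $M\mapsto\mathfrak M(M)$ from lattices in crystalline representations of $\operatorname{Gal}_E$ to Breuil–Kisin modules over $W[[u]]$, compatible with exterior powers [Kis17, §1.1]. The étale $\varphi$-module attached to $\mathfrak M(M)$ is that of $M$. The module $D(M)=\varphi^*(\mathfrak M(M)/u)$ is a lattice in $D_{\rm cris}(M[1/p])$. If the jumps of the Hodge filtration are non-negative, then $\varphi$ preserves $\mathfrak M(M)$. Our functors are covariant, so $\mathbb Q_p(-1)$ has jump and slope $1$.

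Second, there is a map $\iota_x\colon\mathcal D(x)\to S_h(k)$ such that
$$\iota_x(D_x)=x,\qquad\iota_x(\varphi D)=F(\iota_x(D)).\tag{4.1}$$
It computes the reduction of Hecke orbits, as follows. A lift $\tilde x\in\mathcal X(\mathcal O_E)$ of $x$ gives a crystalline representation on $V_p$, with a stable lattice $\Lambda_1\in\mathcal L$ such that $D(\Lambda_1)=D_x$. Any $\Lambda\in\mathcal L$ becomes stable after enlarging $E$, and defines a Hecke translate $\tilde x_\Lambda$. Then
$$\tilde x_\Lambda\ \text{ reduces to }\ \iota_x(D(\Lambda)).\tag{4.2}$$
For $\mathrm{GSpin}(V)$ this is proved in [Kis17, §§1.2 and 1.4]; see in particular Proposition 1.4.4 there. The map constructed there is equivariant for the centre, and $\mathcal D(x)$ is the quotient of its source by $p^{\mathbb Z}$. It therefore descends to $\iota_x$.

**Lemma 4.3.** Suppose that the Hodge jumps of $M$ are non-negative. If $M'\subseteq M$ is a saturated submodule fixed by $\operatorname{Gal}_E$, then $M'\otimes W$ is saturated in $D(M)$.

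*Proof.* The map $M'/p\to\mathfrak M(M)/p$ takes values in the vectors fixed by $\varphi$. It is injective, as one sees on étale $\varphi$-modules. Since $\varphi(u)=u^p$, a fixed vector divisible by $u$ is divisible by every power of $u$, hence is zero. Thus $M'/p$ injects into the fixed vectors of $\mathfrak M(M)/(p,u)$. Fixed vectors that are independent over $\mathbb F_p$ are independent over $k$. ∎

**Proposition 4.4.** For every lift $\tilde x$ there is an isotropic subspace $N\subset V_p$ of dimension $h$, with $N^\perp/N=V_0$, such that $\tilde x_\Lambda$ reduces to $\iota_x(\kappa(\Lambda))$ for all $\Lambda\in\mathcal L$.

*Proof.* The slopes of $\mathbf D_-$ add up to $-1$. Its Hodge jumps add up to at least $-1$, and to at most $-1$ by weak admissibility of $D_x[1/p]$. Hence $\mathbf D_-$ is weakly admissible, and equals $D_{\rm cris}(N)$ for a subrepresentation $N$. The subspace $N$ is isotropic because $\mathbf D_-$ is.

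The representations $(\det N)(-1)$ and $N^\perp/N$ are crystalline with all Hodge jumps zero. They are therefore unramified, hence trivial. This identifies $N^\perp/N$ with $V_0$.

By (4.2), it remains to show that $D(\Lambda)=D_-\oplus D_0\oplus D_+$ corresponds to $\kappa(\Lambda)$. The lattices $(\bigwedge^j\Lambda)(-1)$ have non-negative Hodge jumps. For $j=h$ and $j=h+1$ respectively, they contain the saturated fixed submodules
$$M'=\det(\Lambda\cap N)(-1),\qquad M''=\big(\det(\Lambda\cap N)\wedge(\Lambda\cap N^\perp)\big)(-1)=M'\otimes\Lambda_0.$$
By Lemma 4.3,
$$M'\otimes W=(\det D_-)(-1),\qquad M''\otimes W=(\det D_-)(-1)\otimes D_0.$$
Comparing the first equality for $\Lambda$ and for $\Lambda_1$ gives $D_-=\varphi^{a(\Lambda)}(D_x\cap\mathbf D_-)$. The second then gives $D_0=\Lambda_0\otimes W$. ∎

### 4.2. From points to cohomology

Let $Y$ be a variety over $k$, let $Y'\subset Y$ be closed, and put $U=Y\setminus Y'$. A *weighted correspondence* on $(Y,Y')$ consists of two proper maps $q_1,q_2\colon C\to Y$ and a morphism of sheaves $\operatorname{tr}\colon q_{1*}\overline{\mathbb Q}_\ell\to\overline{\mathbb Q}_\ell$ on $U$. We require that $q_1^{-1}Y'=q_2^{-1}Y'$ as sets, and that $q_1$ is finite over $U$.

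Such a correspondence acts on $H^i(Y,Y')$ by $\operatorname{tr}\circ\, q_2^*$. The stalk of $\operatorname{tr}$ at $x\in U(k)$ assigns a weight $m_c$ to each $c\in q_1^{-1}(x)$. The correspondence therefore also acts on zero-cycles of $U$, by $x\mapsto\sum m_c\,q_2(c)$. Both actions are compatible with linear combinations and with composition, the action on cohomology being contravariant.

**Lemma 4.5.** A weighted correspondence that acts as zero on zero-cycles of $U$ acts as zero on $H^i(Y,Y')$.

*Proof.* Replacing $C$ by its image in $Y\times Y$, with the induced trace, changes neither action. All weights then vanish, so $\operatorname{tr}=0$. ∎

*Proof of Theorem 4.1.* Let $T\in\mathcal H$ be the operator of a double coset, and let $C_T\to X\times X$ be its Hecke correspondence. Let $\mathcal C_T$ be the normalization of $\mathcal X\times\mathcal X$ in $C_T$. It is flat over $\mathbb Z_p$ and finite over $\mathcal X\times\mathcal X$. The projections $q_1,q_2$ to $\mathcal X$ are proper, because good reduction is invariant under isogeny and the Kuga–Satake morphism is finite.

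By flatness, every $c\in\mathcal C_T(k)$ lifts to characteristic zero. Hence $x=q_1(c)$ and $q_2(c)$ have the same slopes. If $x\in S_h(k)$, Proposition 4.4 shows that $q_2(c)$ lies in the support of $\iota_x(\overline T D_x)$. This finite set does not depend on the lift. Therefore $q_1$ is finite over $\mathcal X\setminus X^{\rm ss}$.

This open scheme is normal, so the trace of the étale map $q_1$ on the generic fibre extends uniquely to it. The weight $m_c$ is the number of points above a lift of $x$ that reduce to $c$. By restriction we get a weighted correspondence on each pair $(Y_h,Y_{h'})$. The graph of $F$ is another one. By Proposition 4.4, Lemma 4.2 and (4.1), their actions on zero-cycles satisfy
$$T\circ\iota_x=\iota_x\circ\overline T,\qquad F\circ\iota_x=\iota_x\circ A.\tag{4.3}$$
By (4.3) and Lemma 4.5, we obtain an action of the commutative algebra $\mathcal H[F]$ on $H^i(Y_h,Y_{h'})$. It is compatible with triples by construction.

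The same trace defines an action of $T$ on $H^i(\mathcal X_W,X^{\rm ss})$. This group maps equivariantly to $H^i(X)$ and to $H^i(X_p,X^{\rm ss})$, and the second map is bijective by (2.1). This proves (i).

Let $R(t,F)\in\mathcal H[F^{\pm1}][t]$ be the remainder of $P(t)$ on division by the monic polynomial $\Delta_h(t,F)$. By Lemma 3.2 and (4.3), its coefficients annihilate the zero-cycles of $S_h$. We clear denominators by a power of $F$, which acts bijectively, and apply Lemma 4.5. The coefficients then annihilate $H^i(Y_h,Y_{h+1})$, which proves (ii). ∎

*Proof of Theorem 1.6.* The theorem for $K$ follows from the theorem for a normal open subgroup with the same component at $p$, by taking invariants. We may thus keep $K^p$ small.

By Lemma 2.2, the space $\mathcal K$ is the intersection of $H^{2r}_{\rm pure}(X_p)$ with the image of $H^{2r}(X_p,X^{\rm ss})$. Both are stable under $\mathcal H$ and $F$, which gives (i).

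A joint eigenvalue $(\theta,\mu)$ on $\mathcal K$ occurs on $H^{2r}(X_p,X^{\rm ss})$, hence on $H^{2r}(Y_h,Y_{h+1})$ for some $h$. By Lemma 2.1,
$$0\le n-2r\le h-1.$$
In $\Delta_h(t,\mu)$, take the factor $t-p^j\mu$ with $j=0$ and the factor $t-p^{n-j}/\mu$ with $j=n-2r$. Their product divides $P_\theta$ by Theorem 4.1. ∎

## 5. The supersingular cycles span the Tate classes

In this section we show that, for many primes, the divisibility in Theorem 1.6 is impossible when $\mu/p^r$ is a root of unity.

### 5.1. Generic primes

Let $R$ be a continuous $\ell$-adic representation of $\operatorname{Gal}_{\mathbb Q}$, unramified almost everywhere. Let $\mathcal G_R$ be the Zariski closure of the image of its semisimplification. We denote by $z(R)$ the multiplicity of the zero weight of a maximal torus of $\mathcal G_R$.

Every element of $\mathcal G_R$ has a power in the identity component $\mathcal G_R^0$, so at least $z(R)$ of its eigenvalues are roots of unity. We call a prime $p$ *generic for $R$* if $\operatorname{Frob}_p$ has exactly $z(R)$ such eigenvalues, counted with multiplicity. A prime that is generic for a direct sum is generic for each summand.

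**Lemma 5.1.**

(i) The generic primes contain a set of density $1/[\mathcal G_R:\mathcal G_R^0]$.

(ii) If $R$ is Hodge–Tate, then $z(R)$ is at most the multiplicity of the Hodge–Tate weight $0$.

*Proof.* The eigenvalues of Galois elements have bounded degree over $\mathbb Q_\ell$. Those that are roots of unity therefore have order dividing a fixed integer $e$. The elements $\gamma\in\mathcal G_R^0$ for which $\gamma^e$ has the eigenvalue $1$ more than $z(R)$ times form a proper closed subset, stable under conjugation. The primes with Frobenius in this subset have density zero [Ser81], and (i) follows from Chebotarev's theorem. For (ii), the Hodge–Tate grading is given by a cocharacter of $\mathcal G_R^0$; see [Ser79]. ∎

### 5.2. The roots of the Hecke polynomial

The space $H^i_{\rm pure}(X)$ is a Hecke-equivariant quotient of the intersection cohomology of the minimal compactification. By [Loo88], [SS90] and [BC83], the latter is the relative Lie algebra cohomology of the discrete spectrum of $G$. Hence the Hecke algebras at the good primes act semisimply on $H^*_{\rm pure}(X)$. Each of the finitely many systems of eigenvalues $\theta=(\theta_p)_p$ comes from a discrete automorphic representation $\pi$ with the infinitesimal character of the trivial representation.

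By Arthur's classification [Art13], in the form given for inner forms in [BMM17, §3], [BLMM17, §3] and [Shi24], the representation $\pi$ has a parameter $\boxplus_i\tau_i[d_i]$. The $\tau_i$ are unitary cuspidal representations of general linear groups, and those with $d_i\ge2$ are self-dual. Put $J_i=\{\frac{d_i-1}2,\frac{d_i-3}2,\dots,\frac{1-d_i}2\}$. We use two properties.

(a) For almost all $p$, the eigenvalues of the Satake parameter of $\pi_p$ in the standard representation are the numbers $\beta p^j$. Here $\beta$ runs over the Satake parameters of $\tau_{i,p}$, and $j\in J_i$.

(b) Let $s$ run over the entries of the infinitesimal character of $\tau_i$, and $j$ over $J_i$. The numbers $s+j$, for all $i$ together, are $\pm\frac n2,\pm(\frac n2-1),\dots$, ending with $\pm\frac12$ or $\pm0$. In particular, no non-zero number is repeated.

**Proposition 5.2.** For every $\theta$ there is a self-dual, semisimple, Hodge–Tate representation $\rho_\theta$ of $\operatorname{Gal}_{\mathbb Q}$ with the following properties.

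(i) The Hodge–Tate weight $0$ has multiplicity at most one.

(ii) For almost all $p$ and all integers $r<n/2$, the roots of $P_{\theta_p}$ of absolute value $p^r$, divided by $p^r$, form a sub-multiset of the eigenvalues of $\rho_\theta(\operatorname{Frob}_p)$.

(iii) If $K$ is the stabilizer of an even unimodular lattice, then $\rho_\theta$ is unramified outside $\ell$ and crystalline at $\ell$.

*Proof.* If $d_i\ge2$, then (b) shows that the entries $s$ of $\tau_i$ are distinct and lie in $\frac{n+1-d_i}2+\mathbb Z$. Thus $\tau_i$ is regular, and algebraic up to a twist. Being self-dual, it is tempered at the finite places [Car12].

Let $I$ be the set of $i$ such that $d_i\ge2$ and $d_i\equiv n+1\bmod2$. For $i\in I$ the entries $s$ are integers. By [BGGT14, Theorem 2.1.1] and [Pat15], there is a semisimple Hodge–Tate representation $\rho_i$ whose Frobenius eigenvalues are the Satake parameters of $\tau_i$, and whose Hodge–Tate weights are the entries $s$. It is unramified, or crystalline at $\ell$, wherever $\tau_i$ is unramified. It is self-dual by Chebotarev's theorem. We put $\rho_\theta=\bigoplus_{i\in I}\rho_i$.

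If $0$ is an entry of $\tau_i$ with $i\in I$, then this block contributes $\frac12$ to the list in (b) for $n$ odd, and $1$ for $n$ even. This happens for at most one $i$, which proves (i).

By (a), the roots of $P_{\theta_p}$ form a sub-multiset of the numbers $\beta p^{j+n/2}$. If $d_i=1$, then $|\beta|>p^{-1/2}$ by [JS81], so the root has absolute value larger than $p^{(n-1)/2}\ge p^r$. If $d_i\ge2$, then $|\beta|=1$. The absolute value is then $p^r$ only for $j=r-n/2$, which forces $i\in I$. This proves (ii).

In case (iii), the group $G$ is split and $\pi$ is unramified at every finite place. By [Taï19], each $\pi_p$ lies in the local packet of the parameter. Such a packet contains an unramified representation only if the parameter is unramified [Taï17, Lemma 4.1.1]. Hence all $\tau_i$ are unramified at all finite places. ∎

Fix $r<n/2$, and let $M_\theta$ be the $\theta$-part of the Galois representation $H^{2r}_{\rm pure}(X)(r)$.

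**Proposition 5.3.** Let $\mathcal T$ be a maximal torus of $\mathcal G=\mathcal G_{M_\theta\oplus\rho_\theta}$.

(i) Every non-zero weight of $\mathcal T$ on $M_\theta$ is a weight on $\rho_\theta$. In particular, a prime that is generic for $\rho_\theta$ and unramified for $M_\theta$ is generic for $M_\theta$.

(ii) The number $z(M_\theta)$ equals the multiplicity of the Hodge–Tate weight $0$ in $M_\theta$.

*Proof.* A power of $F$ fixes each supersingular cycle. Hence an eigenvector of $F$ in $H^{2r}_{\rm pure}(X_p)$ whose eigenvalue $\mu$ is not of the form $\zeta p^r$ lies in $\mathcal K$. If it lies in the $\theta$-part, then $\mu$ is a root of $P_{\theta_p}$ by Theorem 1.6, and $|\mu|=p^r$ by purity.

Let $e$ be as in the proof of Lemma 5.1. By Proposition 5.2 (ii), almost all Frobenius elements $\gamma$ satisfy
$$\det(t-\gamma^e\mid M_\theta)\ \Big|\ \big((t-1)\det(t-\gamma^e\mid\rho_\theta)\big)^{\dim M_\theta}.$$
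This condition is closed, so it holds on $\mathcal G$. Evaluating it at a general point of $\mathcal T$ gives the first assertion of (i). The second follows by conjugating the semisimple part of a power of Frobenius into $\mathcal T$.

We conjugate the Hodge–Tate cocharacter into $\mathcal T$. Suppose that a non-zero weight $\chi$ of $M_\theta$ vanishes on it. Then $\chi$ and $-\chi$ are distinct weights of the self-dual representation $\rho_\theta$, both of Hodge–Tate weight $0$. This contradicts Proposition 5.2 (i), and (ii) follows. ∎

*Proof of Theorem 1.3.* Let $R=\bigoplus_\theta\rho_\theta$. We take the primes that are generic for $R$, omitting finitely many. They contain a set of positive density by Lemma 5.1.

Suppose that $\mathcal K$ meets $\operatorname{Ta}H^{2r}(X_p)$ non-trivially. By Theorem 1.6, some $P_{\theta_p}$ is divisible by $(t-\zeta p^r)(t-\zeta^{-1}p^r)$, with $\zeta$ a root of unity. By Proposition 5.2 (ii), at least two eigenvalues of $\rho_\theta(\operatorname{Frob}_p)$, counted with multiplicity, are roots of unity. But $z(\rho_\theta)\le1$ by Proposition 5.2 (i) and Lemma 5.1 (ii). This contradicts the choice of $p$.

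The space $\operatorname{Ta}H^{2r}(X_p)$ lies in $H^{2r}_{\rm pure}(X_p)$, and is Poincaré dual to $\operatorname{Ta}H_c^{2n-2r}(X_p)$. The classes of the supersingular cycles lie in the latter space, and we have shown that their annihilator is zero. This proves (i). By Proposition 5.3, the dimension is $\sum_\theta z(M_\theta)=h^{r,r}(X)$, which proves (ii).

In the unimodular case, consider a faithful representation of $\mathcal G_R/\mathcal G_R^0$. It lies in the tensor category generated by $R$. By Proposition 5.2 (iii), it is unramified outside $\ell$ and crystalline at $\ell$. Since its image is finite, it is also unramified at $\ell$, hence trivial by Minkowski's theorem. Thus $\mathcal G_R$ is connected, and the density is one. ∎

## 6. The Tate conjecture on toroidal compactifications

In this section we deduce Theorem 1.4 by accounting for the boundary.

**Lemma 6.1.** Let $B$ be an irreducible component of the boundary of $\overline X_{\mathbb C}$. Then $H^{s,s}(B)$ is spanned by algebraic classes, for every $s$.

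*Proof.* For a variety $Y$, consider the part of lowest weight $W_{-2s}H^{\rm BM}_{2s}(Y)$ of its Borel–Moore homology. Call $Y$ *admissible* if, for all $s$, the component of type $(-s,-s)$ of this group is spanned by algebraic classes. The localization sequence is right exact on these groups, so a variety with admissible strata is admissible. The image of an admissible variety under a finite surjective map is admissible as well.

The strata of $B$ are tori, or finite images of fibre powers $\mathcal E^{n-2}$ of a universal elliptic curve over an open modular curve $C$. Tori are admissible. The pure cohomology of $\mathcal E^{n-2}$ consists of the monodromy invariants of the fibre, and of Tate twists of the groups $H^1_{\rm par}(C,\operatorname{Sym}^m)$. The invariants are generated by divisor classes, by the first fundamental theorem for $\mathrm{SL}_2$. The parabolic cohomology has only the Hodge types $(m+1,0)$ and $(0,m+1)$. ∎

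*Proof of Theorem 1.4.* Put $j=2n-2r\ge n+1$. Let $I\subseteq H^j(\overline X)$ be the image of $H^j_c(X)$, and let $J$ be the span of the algebraic classes over $\overline{\mathbb Q}$ supported on the boundary.

The boundary of the minimal compactification $X^*$ has dimension at most one, so $H_c^j(X)\to IH^j(X^*)$ is surjective. Hence $H^j_c(X)\to H^j_{\rm pure}(X)$ is surjective. It follows that $H^j(\overline X)$ is the sum of $I$ and the Gysin images of the boundary components. By Lemma 6.1, the representation
$$Q_r=\big(H^j(\overline X)/(I+J)\big)(n-r)$$
does not have the Hodge–Tate weight $0$. Thus $z(Q_r)=0$.

We take the primes that are generic for $R\oplus\bigoplus_rQ_r$. We omit finitely many, so that $\overline X$ and its boundary have good reduction extending $X_p$. Then
$$\operatorname{Ta}H^j(\overline X_p)=\operatorname{Ta}I+J.$$
The first summand is spanned by supersingular cycles by Theorem 1.3, and the second by reductions of boundary cycles.

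The space $I$ is dual to $H^{2r}_{\rm pure}(X)$, so $\dim\operatorname{Ta}I=h^{n-r,n-r}(I)$. The quotient $(I+J)/I$ is entirely of type $(n-r,n-r)$, while $Q_r$ contributes nothing to this type. The total dimension is therefore $h^{n-r,n-r}(\overline X)=h^{r,r}(\overline X)$. This proves (i).

The class of a numerically trivial cycle of codimension $r$ lies in $\operatorname{Ta}H^{2r}(\overline X_p)$. By (i) it is orthogonal to the dual space, so it vanishes. This proves (ii). ∎

## 7. Further generalizations

In this section we describe the limits of the method.

We construct cycles of small dimension, and not of small codimension. For the primes of Theorem 1.4 and $r<n/2$, duality shows that the Tate conjecture in *codimension* $r$ is equivalent to the agreement of homological and numerical equivalence in *dimension* $r$. If $r<(n+1)/3$, the Tate conjecture in codimension $r$ follows from [BLMM17] and Lemma 6.1, since the Tate part has dimension $h^{r,r}$. The codimensions $(n+1)/3\le r\le n/2$ remain open.

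We also do not treat all primes. Theorem 1.6 gives a criterion at each good prime, in terms of Hecke eigenvalues. When the Hecke polynomial has a double root at $\pm p^r$, we do not know whether the corresponding Tate classes are algebraic.

The arguments of Section 4 use only that the non-supersingular points admit a Hodge–Newton decomposition with a Lubin–Tate factor. We expect them to extend to orthogonal Shimura varieties over totally real fields, and to unitary Shimura varieties of signature $(n,1)$ at inert primes. We have not carried this out.

## 8. Examples of Tate classes that do not lift

In this section we exhibit a Galois representation in $H^{2r}(X)$ that has no invariants under any open subgroup, but acquires Tate classes modulo almost every prime.

*Proof of Proposition 1.5.* Let $n\equiv11\bmod24$, so that $r=(n+1)/3$ is even. Let $V$ be spanned by $L\oplus\langle2\rangle$, where $L$ is even unimodular of signature $(n-1,2)$. Then $G$ is split at every finite place.

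Choose a newform $f$ of weight $r+1$ without complex multiplication. Its adjoint lift $\tau$ is a cuspidal representation of $\mathrm{GL}_3$ of orthogonal type [GJ78], with infinitesimal character $(r,0,-r)$. Hence $\tau[r]$ is a parameter for $G$ with the infinitesimal character of the trivial representation. Its component group is trivial, so every member of its packet is discrete automorphic [Taï19].

The archimedean packet contains the cohomological representation attached to the Levi subgroup $\mathrm U(r-1,1)\times\mathrm{SO}(r+1)$. This representation has cohomology of type $(2r,0)$; see [VZ84]. Let $\theta$ be the associated system of eigenvalues. For $K$ small enough, $M_\theta$ therefore has a non-zero Hodge–Tate weight.

The representation $\rho_\theta$ is the adjoint of the Galois representation of $f$, and its image is Zariski dense in $\mathrm{SO}_3$ by [Rib77]. By Proposition 5.3 (i), the torus $\mathcal T$ acts faithfully on $\rho_\theta$. Hence $\mathcal G^0=\mathrm{SO}_3$, and the semisimplification of $M_\theta$ restricts to this group as
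$$\operatorname{Ad}^{\oplus a}\oplus\,\mathbf 1^{\oplus b},\qquad a\ge1.$$
The dual of $M_\theta$ contains at most $b$ independent Tate classes over any number field. On the other hand, $M_\theta$ contributes $z(M_\theta)=a+b$ to $h^{r,r}(X)$.

Every other system $\theta'$ contributes at most $z(M_{\theta'})$ Tate classes. Since $2r\le n-2$, the group $H^{2r}(X)$ is pure, so these contributions exhaust its dual $H_c^{2n-2r}(X)$. The claim follows. ∎
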